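\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\En}{\mathsf{H}}
\newcommand{\me}{\mathbf{e}}
\newcommand{\mb}{\mathbf{b}}
\newcommand{\mh}{\mathbf{h}}
\newcommand{\Ec}{E^{\mathrm{c}}}
\newcommand{\Ep}{E^{\mathrm{pt}}}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ent}{Ent}

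\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title{Ideal magnetohydrodynamics from point charges at fixed density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ideal magnetohydrodynamics describes a plasma as a perfectly conducting fluid. We derive its isothermal equations from a neutral system of point charges at fixed density and temperature. The charges interact through the untruncated Coulomb force and a repulsive core, and are coupled to a transverse Maxwell field with an ultraviolet cutoff. They are also subject to a momentum-conserving thermostat whose rate vanishes in the limit. The proof combines a modulated free energy with a study of infinite Coulomb systems, from which both the pressure law and Ohm's law follow.
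\end{abstract}

\section{Introduction and main results}

Consider $N$ point charges in the torus $\T_L=(\R/L\mathbb Z)^3$, with $N$ of order $L^3$. There are $S$ species, with masses $m_a>0$ and charges $q_a\ne0$, and their numbers satisfy $\sum_aq_aN_a=0$. Particle $i$ has species $a_i$, and we write $m_i,q_i$ for its mass and charge. The potential energy is
\[
U=\sum_{i<j}\big(q_iq_jG_L+V_{a_ia_j}\big)(x_i-x_j),\qquad -\Delta G_L=\delta_0-L^{-3},\quad \int_{\T_L}G_L=0 .
\]
The cores $V_{aa'}=V_{a'a}\ge0$ prevent opposite charges from collapsing. They are radial, compactly supported and smooth away from the origin. Near the origin they are positive multiples of $|x|^{-\gamma}$, with $1<\gamma<3$.

The charges are coupled to a transverse electromagnetic field $(E,B)$. We use the Coulomb gauge, and units in which the speed of light is one. A classical field requires an ultraviolet cutoff (see \cite{Sp}), which we choose as follows. Let $\mathcal V$ be the space of divergence-free fields on $\T_L$ with frequencies $|k|\le K$, constants included. Let $\Pi$ be the orthogonal projection onto $\mathcal V$, and set $\mathcal A=1+(r^2\Delta)^{2\kappa}$, where $\kappa\geq1$ is a fixed integer. For $E,B\in\mathcal V$, the equations of motion are
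\begin{equation}\label{eq:ODE}
\left\{
\begin{array}{l}
\dot x_i=v_i,\qquad m_i\dot v_i=-\na_{x_i}U+q_i\big(E(x_i)+v_i\times B(x_i)\big),\medskip\\
\pa_tB=-\curl E,\qquad \pa_tE=\curl B-\mathcal A^{-1}\Pi j,\qquad j=\sum_iq_iv_i\delta_{x_i}.
\end{array}\right.
\end{equation}
The cutoff does not affect the Coulomb force. The flow preserves Lebesgue measure and the energy
\[
\En=\sum_i\frac{m_i}2|v_i|^2+U+\frac12\int_{\T_L}\big(E\cdot\mathcal AE+B\cdot\mathcal AB\big),
\]
so it is global when the initial positions are distinct.

On lengths and times of order $L$, such a system should behave as a perfectly conducting fluid. At constant temperature, the densities $n=(n_a)$, the velocity $u$ and the fields $\me,\mb$ should solve the equations of \emph{ideal magnetohydrodynamics} on the unit torus $\T^3$:
\begin{equation}\label{eq:MHD}
\left\{
\begin{array}{l}
\pa_tn_a+\div(n_au)=0,\qquad q\cdot n=0,\smallskip\\
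\pa_t(\rho u+\me\times\mb)+\div\big(\rho u\otimes u+P(n)I+\mathsf M(\me,\mb)\big)=0,\smallskip\\
\pa_t\mb+\curl\me=0,\qquad\div\mb=0,\qquad \me+u\times\mb=0 .
\end{array}\right.
\end{equation}
Here $\rho=\sum_am_an_a$, and $\mathsf M(\me,\mb)=\frac12(|\me|^2+|\mb|^2)I-\me\otimes\me-\mb\otimes\mb$ is the Maxwell stress. The last relation is the ideal Ohm law. This form of the equations retains the displacement current and is often called semirelativistic \cite{Go}. Once the speed of light $c$ is restored, it differs from the classical form by terms of order $c^{-2}$.

For particles with finite-range interactions, Olla, Varadhan and Yau \cite{OVY} derived the Euler equations by the relative entropy method of \cite{Yau}. They added a weak noise to the velocities, which supplies the ergodicity that one cannot prove for the deterministic flow. For charged particles, the rigorous limits known to us concern other regimes. Mean-field limits lead to Vlasov equations (see \cite{DJ,HL} for recent results without cutoff), and magnetohydrodynamic models have been obtained from collisional kinetic equations \cite{JM,AS}. For cold data, fluid equations follow from modulated energies, starting either from Vlasov equations \cite{Br,BMP} or from particles \cite{Se,HI}. We modulate the kinetic energy by the limiting velocity as in these works.

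To our knowledge, neither \eqref{eq:MHD} nor its special case $\mb=0$ has been derived from a Coulomb system at fixed density and temperature. There are three obstacles. The Coulomb force is not integrable at infinity, so the standard theory of Gibbs states does not apply. Ohm's law is not a conservation law, and must be shown to hold in every local equilibrium. Finally, the natural density of field momentum has a flux that is not controlled by the energy.

Like \cite{OVY}, we add a weak noise. We use the thermostat of Lowe \cite{Lo}, at temperature one. At rate $\theta w(x_i-x_j)$, the relative velocity $v_i-v_j$ is replaced by an independent centred Gaussian of covariance $(m_i^{-1}+m_j^{-1})I$, and $m_iv_i+m_jv_j$ is kept fixed. The function $w$ is even and continuous, with $0<w(x)\lesssim(1+|x|)^{-6}$, and $x_i-x_j$ denotes the shortest representative. As $L\to\infty$ we assume
\begin{equation}\label{eq:scal}
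\theta\to0,\qquad\theta L\to\infty,\qquad r/L\to0,\qquad K\to0,\qquad(rK)^{2\kappa}\ge L^3 .
\end{equation}
For instance, one can take $r=L^\alpha$, $K=L^{-\alpha/2}$ and $\kappa\ge3/\alpha$, for any $\alpha\in(0,1)$.

We prove two results.
\begin{enumerate}
\item[(i)] In any range of densities where the free energy is smooth and strictly convex, we obtain \eqref{eq:MHD} with the \textbf{exact pressure of the Coulomb system}.
\item[(ii)] With no regularity assumption on the free energy, we obtain an error bound for any \textbf{approximate equation of state}. This applies to weakly coupled plasmas.
\end{enumerate}

\subsection{The hydrodynamic limit with the exact pressure}

Let $\mathcal N=\{n\in[0,\infty)^S:q\cdot n=0\}$. For $n\in\mathcal N$ with positive entries, the free energy per unit volume is
\begin{equation}\label{eq:f}
f(n)=-\lim_{L\to\infty}\frac1{L^3}\log\int_{\T_L^N}e^{-U}\frac{\dd x_1\cdots\dd x_N}{\prod_aN_a!},\qquad\frac{N_a}{L^3}\to n_a .
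\end{equation}
Limits of this type go back to Lieb and Lebowitz \cite{LL}. The existence of this one is part of Proposition~\ref{prop:init}.

Fix a relatively open set $\mathcal O\subset\mathcal N\cap(0,\infty)^S$ and a function $f_0\in C^\infty(\mathcal O)$ with positive definite Hessian. Derivatives are taken in the hyperplane $q^\perp$. Set $P=n\cdot\na f_0-f_0$. Throughout the paper, $(n,u,\mb)$ is a smooth solution of \eqref{eq:MHD} on $[0,T]\times\T^3$ such that
\[
n(t,x)\in\mathcal O,\qquad|u(t,x)|<1,\qquad L^{-3}N_a\to\int_{\T^3}n_a(0,x)\,\dd x .
\]
We write $\mu=\na f_0(n)$ and $\mh=\mb-u\times\me$.

Let $\nu$ be the product of three measures: $e^{-U}\dd x_1\cdots\dd x_N/\prod_aN_a!$, the normalized Maxwellian law of the velocities, and the normalized Gaussian law on $\mathcal V^2$ defined by the field energy. For a law $F$, set $\cF(F)=\int\log(\dd F/\dd\nu)\,\dd F$. The initial law $F_0$ is assumed to be symmetric within each species, with $\cF(F_0)<\infty$. We denote by $F_s$ the law at microscopic time $s$. With all microscopic quantities evaluated at time $Lt$, the \emph{modulated free energy} is
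\begin{equation}\label{eq:H}
\begin{aligned}
\sH_L(t)={}&\frac{\cF(F_{Lt})}{L^3}+\frac1{L^3}\E\bigg[\sum_i\Big(\frac{m_i}2|u|^2-\mu_{a_i}\Big)\Big(t,\frac{x_i}L\Big)-\mathcal P_{u(t)}-\int_{\T_L}\mh\Big(t,\frac yL\Big)\cdot B\,\dd y\bigg]\\
&+\int_{\T^3}\Big(P(n)+\frac{|\mb|^2-|\me|^2}2\Big)\dd x,
\end{aligned}
\end{equation}
where, with $\Ep=-\sum_iq_i\na G_L(\cdot-x_i)$,
\[
\mathcal P_u=\sum_im_i\,u\Big(\frac{x_i}L\Big)\cdot v_i+\int_{\T_L}u\Big(\frac yL\Big)\cdot\big((\mathcal AE+\Ep)\times B\big)\,\dd y .
\]
The term $(\mathcal A-1)E\times B$ acts as a corrector: it makes the momentum flux controlled by the energy. For $\varphi\in C^\infty(\T^3)$, we measure the distance to the fluid solution by
\begin{align*}
\mathrm{Err}_L(t,\varphi)={}&\sum_a\bigg|\frac1{L^3}\sum_{a_i=a}\varphi\Big(\frac{x_i}L\Big)-\int\varphi n_a\bigg|+\bigg|\frac1{L^3}\sum_i\varphi\Big(\frac{x_i}L\Big)m_iv_i-\int\varphi\rho u\bigg|\\
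&+\bigg|\int\varphi\,\big((E+\Ep)(L\,\cdot)-\me\big)\bigg|+\|B(L\,\cdot)-\mb\|_{L^2(\T^3)} .
\end{align*}

\begin{thm}\label{thm:1}
Assume \eqref{eq:scal}, and that $f=f_0$ on $\mathcal O$. If $\limsup_L\sH_L(0)\le0$, then
\[
\sup_{t\in[0,T]}|\sH_L(t)|\to0\qquad\text{as }L\to\infty .
\]
Moreover, $\sup_{t\in[0,T]}\E\,\mathrm{Err}_L(t,\varphi)\to0$ for every $\varphi\in C^\infty(\T^3)$.
\end{thm}

\begin{rem}
We comment on the scope of this result.
\begin{itemize}
\item[(i)] The density and the Coulomb coupling are fixed and need not be small. We assume neither screening nor uniqueness of Gibbs states.
\item[(ii)] For $\mb=0$, the limit is the compressible isothermal Euler system with the Coulomb equation of state.
\item[(iii)] The regularity of $f$ is the usual one-phase hypothesis, as in \cite{OVY}, and we do not verify it. For dilute Coulomb systems, closely related clustering properties are proved in \cite{BF}. Theorem~\ref{thm:2} does not need this hypothesis.
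\item[(iv)] We do not remove the thermostat or the cutoff of the transverse field, and we do not derive an equation for the temperature.
\end{itemize}
\end{rem}

\subsection{Approximate equations of state and weakly coupled plasmas}

\begin{thm}\label{thm:2}
Assume \eqref{eq:scal}. There are $\eta_0,C>0$ with the following property. If $\sup_{\mathcal O}|f-f_0|\le\eta\le\eta_0$ and $\limsup_L\sH_L(0)\le\eta$, then
\[
\limsup_{L\to\infty}\sup_{t\in[0,T]}|\sH_L(t)|\le C\eta^{1/2},\qquad
\limsup_{L\to\infty}\sup_{t\in[0,T]}\E\,\mathrm{Err}_L(t,\varphi)\le C(1+\|\varphi\|_\infty)\eta^{1/4}.
\]
The constants are uniform when $(q_a,V_{aa'})$ is replaced by $(\sqrt\lambda\,q_a,\lambda V_{aa'})$, $0<\lambda\le1$. If $\mathcal O$ is bounded and $f_0=\sum_an_a(\log n_a-1)$, so that $P=\sum_an_a$, then $\sup_{\mathcal O}|f-f_0|=O(\lambda)$.
\end{thm}

\subsection{On the preparation of the initial data}

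The assumption on $\sH_L(0)$ can always be met.

\begin{prop}\label{prop:init}
The limit \eqref{eq:f} exists. Moreover, there are initial laws such that
\[
\limsup_{L\to\infty}\sH_L(0)\le\int_{\T^3}(f-f_0)(n(0,x))\,\dd x .
\]
\end{prop}

In particular, the theorems apply to the local Gibbs law, which is the law that minimizes $\sH_L(0)$.

Section~\ref{sec2} concerns infinite systems in equilibrium. The two theorems are proved in Sections~\ref{sec3} and~\ref{sec4}, and Proposition~\ref{prop:init} in Section~\ref{sec5}.

\section{Infinite Coulomb systems in equilibrium}\label{sec2}

\subsection{Energy, stress and entropy}

We express the Coulomb energy and forces through the electric field and its stress tensor, as in \cite{LS,Se}. Let $G=1/(4\pi|x|)$, and let $\chi$ be a smooth radial probability density with small support. By Newton's theorem,
\[
W_{aa'}=V_{aa'}+q_aq_{a'}(G-G*\chi*\chi)
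\]
is compactly supported. If $\supp\chi$ is small enough, $W_{aa'}$ is nonnegative and comparable to $|x|^{-\gamma}$ near $0$. It is integrable, and $|x||\na W|\lesssim1+W$. We omit the species indices and write $x_{ij}=x_i-x_j$.

For a configuration $X$ of positions and species, set $\varrho[X]=\sum_iq_i\chi(\cdot-x_i)$. On the torus, let $\Ec=-\na G_L*\varrho$. Up to an additive constant of the form $\sum_ac_aN_a+o(L^3)$,
\begin{equation}\label{eq:U}
U=\frac12\int_{\T_L}|\Ec|^2+\sum_{i<j}W(x_{ij}).
\end{equation}
We take \eqref{eq:U} as the definition of $U$ from now on, and shift $f$ and $f_0$ by the corresponding linear function. This leaves $P$ unchanged and changes $\sH_L$ by $o(1)$. Since $W\gtrsim1$ near $0$, every unit cube $\square$ satisfies
\begin{equation}\label{eq:ss}
\#(X\cap\square)^2\lesssim1+\sum_{i\ne j:\ x_i,x_j\in\square}W(x_{ij}).
\end{equation}

Let $\cE$ be curl-free with $\div\cE=\varrho$, and let $F_i=q_i\chi*\cE(x_i)-\sum_{j\ne i}\na W(x_{ij})$. For every test field $\psi$, with $(\na\psi)_{kl}=\pa_l\psi_k$,
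\begin{equation}\label{eq:force}
\begin{aligned}
\sum_i\psi(x_i)\cdot F_i={}&\int\na\psi:\mathsf M(\cE,0)+\sum_iq_i\int\chi(y-x_i)\big(\psi(x_i)-\psi(y)\big)\cdot\cE(y)\,\dd y\\
&-\frac12\sum_{i\ne j}\big(\psi(x_i)-\psi(x_j)\big)\cdot\na W(x_{ij}).
\end{aligned}
\end{equation}
Accordingly, we define the energy density and the stress at the origin by
\begin{align*}
\mathfrak e&=\frac12\big(|\cE(0)|^2+|B(0)|^2\big)+\frac12\sum_{i\ne j}\chi(x_i)W(x_{ij}),\\
\mathsf T&=\mathsf M(\cE(0),B(0))+\sum_iq_i\chi(x_i)\,\cE(0)\otimes x_i-\frac12\sum_{i\ne j}\chi(x_i)\na W(x_{ij})\otimes x_{ij}.
\end{align*}
Let $\tau_z$ denote translation by $z$. By \eqref{eq:ss}, there are $C_0,R_0$ such that
\begin{equation}\label{eq:T}
|\mathsf T|\le C_0\Big(1+\mathfrak e+\int_{|z|\le R_0}\mathfrak e\circ\tau_z\,\dd z\Big).
\end{equation}

A \emph{state} is a stationary ergodic law $Q$ on configurations in $\R^3$ with two properties. Its mean $W$-energy per unit volume is finite, and the spectral measure $\mathfrak m$ of the (uncentred) field $\varrho$ satisfies $\int|k|^{-2}\dd\mathfrak m<\infty$. Its intensity $n(Q)$ then belongs to $\mathcal N$.

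Fix $\vartheta\in C_c^\infty(\R^3;[0,1])$ equal to $1$ near $0$, and put $\vartheta_R=\vartheta(\cdot/R)$. For a state, the limit
\begin{equation}\label{eq:E0}
E^\circ=-\lim_{R\to\infty}\na(G\vartheta_R)*\varrho
\end{equation}
exists in mean square, because $|k|^2\widehat{G\vartheta_R}(k)$ is bounded and tends to $1$ for $k\ne0$. The field $E^\circ$ is a function of $X$. It is centred and curl-free, and $\div E^\circ=\varrho$.

Conversely, suppose that $\cE$ is square integrable, jointly stationary with $X$, and has divergence $\varrho$. The spectral representation gives $\int|k|^{-2}\dd\mathfrak m=\E|E^\circ(0)|^2\le\E|\cE(0)|^2$. If $\cE$ is also curl-free, then $\cE-E^\circ$ is constant in space.

Let $\cU(Q)$ and $\mathcal T(Q)$ be the means of $\mathfrak e$ and $\mathsf T$ with $(\cE,B)=(E^\circ,0)$. Let $\pi$ be the Poisson process of intensity one for each species, and let $\Ent$ denote relative entropy. For a stationary law $Q$, set
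\[
\cS(Q)=\sup_\Lambda\frac{\Ent(Q_\Lambda|\pi_\Lambda)}{|\Lambda|}-S ,
\]
where $\Lambda$ ranges over parallelepipeds. We use the following standard facts (see \cite{GZ}). Entropy relative to $\pi$ is superadditive over disjoint regions. The supremum above is the limit along large cubes, and $\cS$ is affine and lower semicontinuous. It follows that $\cS(Q)$ is at least the average of $\cS$ over the ergodic components of $Q$: group the components according to finer and finer finite partitions, and apply Fatou's lemma.

For $n\in\mathcal N$, define the convex function
\begin{equation}\label{eq:fvar}
f(n)=\inf\Big\{\sum_k\lambda_k(\cU+\cS)(Q_k):\ \sum_k\lambda_kn(Q_k)=n\Big\},
\end{equation}
where the infimum is over finite convex combinations of states. It is finite, since neutral Poisson processes are states in dimension three. We work with this definition, and show in Section~\ref{sec5} that it agrees with \eqref{eq:f}.

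\subsection{Equilibrium in a uniform field}

A \emph{cylinder function} is a function $\Phi(\sum_ih_1(x_i,a_i),\dots,\sum_ih_k(x_i,a_i))$ with $\Phi\in C_b^1$ and $h_l(\cdot,a)\in C_c^\infty$. Let $\alpha$ be a cylinder function and $\psi\in C_c^\infty(\R^3;\R^3)$. The pair $(\alpha,\psi)$ is \emph{admissible} if, for some $\eps>0$, $\alpha$ vanishes unless the particles within the range of $W$ from $\supp\psi$ are $\eps$-separated.

We shall use the following cutoffs. Given a ball and $M\ge1$, choose bump functions $0\le h_l\le1$ with $|\na h_l|\lesssim M$, whose supports have diameter $O(1/M)$ and bounded overlap. We require that any two points of the ball at distance less than $1/M$ lie in a common set $\{h_l=1\}$. Let $\varkappa$ be a smooth cutoff equal to $1$ below $5/4$ and to $0$ above $7/4$, and set $c_M=\prod_l\varkappa(\sum_ih_l(x_i))$. This cylinder function vanishes unless the particles in the ball are $1/M$-separated. It equals $1$ near any configuration of distinct points once $M$ is large. Only particles with a neighbour at distance $O(1/M)$ contribute to its derivative, so for large $M$,
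\begin{equation}\label{eq:cM}
\sum_i|\na_{x_i}c_M|\lesssim M^{1-\gamma}\sum_{i\ne j\text{ near the ball}}W(x_{ij}).
\end{equation}

Let $F_i^\circ$ be the force $F_i$ computed with $\cE=E^\circ$. For $Y\in\R^3$, define
\[
I_Y(\alpha,\psi)=\sum_i\Big(\div_{x_i}\big(\alpha\,\psi(x_i)\big)+\alpha\,\psi(x_i)\cdot(F_i^\circ+q_iY)\Big).
\]
The next proposition is the source of both Ohm's law and the pressure law. We write $|n|_1=\sum_an_a$.

\begin{prop}\label{prop:eq}
Let $Q$ be a state with $n=n(Q)\ne0$, and let $Y\in\R^3$. Suppose that $\E_QI_Y(\alpha,\psi)=0$ for all admissible pairs. Then
\[
Y=0,\qquad(\cU+\cS)(Q)=f(n),\qquad\mathcal T(Q)+|n|_1I=p(n)I,
\]
where $p(n)=-\frac{\dd}{\dd s}\big[sf(n/s)\big]_{s=1}$. In particular, this derivative exists.
\end{prop}

To prove it, we replace the particles in a large cube by a competitor, without creating a large field outside. Screening constructions serve a similar purpose in \cite{LS}. In dimension three, random thinning is enough, because an independent charge fluctuation costs only a bounded energy.

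Write $\Lambda_\ell=(0,\ell)^3$ and $\zeta_\ell=\zeta(\cdot/\ell)$, and let $3\Lambda_\ell$ be the concentric cube of side $3\ell$. Set $\|g\|_*=\|(\ell^{-2}-\Delta)^{-1/2}g\|_{L^2(\R^3)}$. If $g$ is supported within a bounded distance of $\Lambda_\ell$, then localization and the Sobolev and Poincar\'e inequalities give
\begin{equation}\label{eq:dual}
\|g\|_{\dot H^{-1}}\lesssim\|g\|_*,\qquad\text{and}\qquad\Big|\int\phi g\Big|\lesssim\|g\|_*\|\na\phi\|_{L^2(3\Lambda_\ell)}\quad\text{if }\int g=0 .
\end{equation}
Let $X^\zeta$ be obtained by selecting each particle of $X$ independently with probability $\zeta_\ell(x_i)$. Let $\pi_\zeta$ be the Poisson process of intensity $\zeta_\ell$ for each species. We write $N(\cdot)\in\mathbb N^S$ for the particle numbers of a finite configuration.

\begin{lem}\label{lem:thin}
Let the law of $X$ be a state $Q$, and let $\zeta\in C_c^\infty((0,1)^3;[0,1])$. Then
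\[
\E\big\|\varrho[X^\zeta]-\div(\zeta_\ell E^\circ)\big\|_*^2\le\Big(C\int\zeta(1-\zeta)+o(1)\Big)\ell^3,
\]
with $C$ independent of $\zeta$. Moreover, in probability, $N(X^\zeta)=n(Q)\ell^3\int\zeta+o(\ell^3)$ and $q\cdot N(X^\zeta)=o(\ell^2)$.
\end{lem}

\begin{proof}
Let $\xi_i\in\{0,1\}$ be the selection marks, and set $Z(y)=\sum_iq_i(x_i-y)\chi(y-x_i)$. By Taylor's formula, the function to be estimated equals
\[
\sum_i\big(\xi_i-\zeta_\ell(x_i)\big)q_i\chi(\cdot-x_i)+\na\zeta_\ell\cdot(Z-E^\circ)+g_2 ,
\]
where $g_2$ is supported near $\Lambda_\ell$ and $|g_2|\lesssim_\zeta\ell^{-2}\sum_i\chi(\cdot-x_i)$.

Given $X$, the terms of the first sum are independent and centred. Since $\chi\in\dot H^{-1}(\R^3)$, they give the main term of the bound. The squared norm of the second term is $\ell^3\|\na\zeta\cdot(Z-E^\circ)(\ell\,\cdot)\|_{H^{-1}}^2$. The function inside this last norm is bounded in $L^2$ in mean square. Its Fourier transform at any fixed frequency tends to zero in mean square, because the spectral measure of $Z-E^\circ$ has no atom at $0$. So this term contributes $o(\ell^3)$. Finally, $\E\|g_2\|_*^2\le\ell^2\E\|g_2\|_2^2=O(\ell)$.

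The integrals of the three terms are $O(\ell^{3/2})$, $o(\ell^2)$ and $O(\ell)$ in probability, which gives the bound on the charge. The statement on $N(X^\zeta)$ is the ergodic theorem.
\end{proof}

We now build the competitor. Fix a finite partition of the unit cube into boxes $D_k$, states $Q_k$ with $\cS(Q_k)<\infty$, and vectors $Y_k\in\R^3$. Assume that $\bar n=\sum_k|D_k|n(Q_k)\ne0$. For small $\delta>0$, choose $\zeta_k,\zeta_k^*\in C_c^\infty(\operatorname{int}D_k;[0,1])$ with $\int\zeta_k=(1-\delta)|D_k|$ and $\zeta_k^*=1$ near $\supp\zeta_k$. Let $\zeta:(0,1)^3\to[0,1]$ be equal to $1$ near every $\supp\zeta_k^*$, with $\int\zeta\ge1-\delta/2$.

\begin{lem}\label{lem:fill}
Let $N^\ell\in\mathbb N^S$ satisfy $\ell^{-3}N^\ell\to\bar n\int\zeta$ and $q\cdot N^\ell=o(\ell^2)$, with $N_a^\ell=0$ whenever $\bar n_a=0$. For large $\ell$, there are a random configuration $X'$ with $N(X')=N^\ell$ and a random field $E'$, both supported in $\Lambda_\ell$, such that
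\begin{align*}
\Ent(\operatorname{law}X'|\pi_\zeta)&\le\Big(\sum_k|D_k|\cS(Q_k)+S+C\delta+o(1)\Big)\ell^3,\\
\E\Big[\frac12\|E'\|_2^2+\sum_{i<j}W(x'_{ij})\Big]&\le\Big(\sum_k|D_k|\cU(Q_k)+C\delta+o(1)\Big)\ell^3,\\
\E\Big\|\varrho[X']-\div\Big(E'+\sum_k\zeta^*_{k,\ell}Y_k\Big)\Big\|_*^2&\le(C\delta+o(1))\ell^3 .
\end{align*}
The intensity of $X'$ is at most $C$, and $\ell^{-3}N(X'\cap\ell D_k)=|D_k|n(Q_k)+O(\delta)+o(1)$. The constants do not depend on $\delta$ or $\ell$.
\end{lem}

\begin{proof}
Sample the $Q_k$ independently, with fields $E_k^\circ$, and let $X_k$ be their $\zeta_k$-thinnings. Condition each sample on an event, of probability tending to one, on which the last two estimates of Lemma~\ref{lem:thin} hold with deterministic error bounds. This multiplies upper bounds for nonnegative expectations by $1+o(1)$. Set $E'=\sum_k\zeta_{k,\ell}E_k^\circ$ and $\zeta_0=\zeta-\sum_k\zeta_k$, so that $\delta/2\le\int\zeta_0\le\delta$.

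The missing particle numbers $N^0=N^\ell-\sum_kN(X_k)$ satisfy
\[
N^0=\bar n\,\ell^3\int\zeta_0+o(\ell^3),\qquad N^0\ge0,\qquad q\cdot N^0=o(\ell^2).
\]
Place these particles independently with density $\zeta_{0,\ell}/\int\zeta_{0,\ell}$, with one modification. For one species $a$ with $\bar n_a>0$, add $(q_aN_a^0)^{-1}\div(\sum_k\zeta_{k,\ell}^*Y_k)$ to this density. The added term has integral zero, is supported in $\{\zeta_{0,\ell}=1\}$, and has relative size $O_\delta(1/\ell)$. Call the resulting configuration $X_0$, and let $X'=X_0\cup\bigcup_kX_k$. The statements on the intensity and the particle numbers hold by construction.

Thinning does not increase relative entropy, so
\[
\Ent(\operatorname{law}X_k|\pi_{\zeta_k})\le\ell^3|D_k|(\cS(Q_k)+S)+o(\ell^3),
\]
where the error accounts for the conditioning. Put $z=\ell^3\int\zeta_0$. Given the $X_k$, the entropy of $X_0$ relative to $\pi_{\zeta_0}$ is
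\[
\sum_a\big(z-N_a^0\log z+\log N_a^0!\big)+o(\ell^3)\le C\delta\ell^3 .
\]
Superposition does not increase relative entropy either. This gives the first bound.

Since $W\ge0$, thinning decreases the $W$-energy. For large $\ell$, different $X_k$ do not interact through $W$. The conditional intensity of $X_0$ is at most $C\zeta_{0,\ell}$ and $W$ is integrable, so pairs involving $X_0$ contribute at most $C\delta\ell^3$. This gives the second bound.

For the third bound, apply Lemma~\ref{lem:thin} to each $X_k$. The conditionally centred part of $\varrho[X_0]$ has mean squared norm at most $C\delta\ell^3$. The conditional mean of $\varrho[X_0]$ is
\[
\chi*\div\Big(\sum_k\zeta_{k,\ell}^*Y_k\Big)+(q\cdot N^0)\frac{\chi*\zeta_{0,\ell}}{\int\zeta_{0,\ell}} .
\]
Removing the first convolution costs $o(\ell^{3/2})$ in $\|\cdot\|_*$. The last term also has norm $o(\ell^{3/2})$, since $\|\cdot\|_*\le\ell\|\cdot\|_2$.
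\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:eq}]
\emph{Step 1: conditional laws.} Let $\Lambda$ be an open cube, and let $X_\Lambda=X\cap\Lambda$. By \eqref{eq:E0}, we have $E^\circ+Y=-\na\phi$ with $\phi=G*\varrho[X_\Lambda]+\phi^{\rm ext}$, where $\phi^{\rm ext}$ is smooth and depends only on the configuration outside $\Lambda$. Hence, for $x_i\in\Lambda$, $F_i^\circ+q_iY=-\na_{x_i}H_\Lambda$, where
\[
H_\Lambda=\frac12\|\varrho[X_\Lambda]\|_{\dot H^{-1}}^2+\int\phi^{\rm ext}\varrho[X_\Lambda]+\sum_{i<j:\ \{x_i,x_j\}\cap\Lambda\ne\emptyset}W(x_{ij}).
\]
We claim that, given the exterior and $N(X_\Lambda)$, the positions in $\Lambda$ have a density proportional to $e^{-H_\Lambda}$.

By a monotone class argument, the hypothesis remains true if $I_Y(\alpha,\psi)$ is multiplied by a bounded measurable function of the configuration outside $\supp\psi$. Take balls $B(y_j,3\eps)$, $j\le k$, with disjoint closures contained in $\Lambda$. Let $\psi$ be supported in $\overline{B(y_1,2\eps)}$ and constant on $B(y_1,\eps)$. A measurable factor can exclude particles from $\Lambda\setminus\bigcup_j\overline{B(y_j,2\eps)}$ and test the exterior of $\Lambda$ arbitrarily. A cylinder function can then impose exactly one particle of prescribed species in each ball, and evaluate any function in $C_c^\infty(\prod_jB(y_j,\eps))$ at their positions. To make the pair admissible, multiply by $c_M$ and restrict to exteriors for which $c_M=1$ near all these configurations. As $M\to\infty$, this covers almost every exterior.

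Thus the conditional law $\varpi$ satisfies $\na_{x_1}(e^{H_\Lambda}\varpi)=0$ in distributions near $(y_1,\dots,y_k)$, and likewise for the other variables. The set of $k$ distinct points of $\Lambda$ is connected, so the claim follows.

\smallskip
\emph{Step 2: comparison.} Take any convex combination in \eqref{eq:fvar} with finite value, and realize its weights by slabs $D_k$. Set $Y_k=-Y$. In Lemma~\ref{lem:fill}, choose $\zeta$ smooth, compactly supported, and equal to $1$ on a cube of volume at least $1-\delta/2$. Let $\mathcal G$ be generated by $X\setminus X^\zeta$ and $N(X^\zeta)$.

By Step 1, the law $\varpi$ of $X^\zeta$ given $\mathcal G$ has a density proportional to $e^{-H}\prod_i\zeta_\ell(x_i)$. Here $H$ denotes $H_{\Lambda_\ell}$ as a function of the selected particles. Hence $\varpi$ minimizes $\Ent(\cdot|\pi_\zeta)+\int H$ among laws with the same particle numbers.

By Lemma~\ref{lem:thin}, there are events $A_\ell$, determined by $N(X^\zeta)$ and of probability tending to one, on which $N^\ell=N(X^\zeta)$ satisfies the assumptions of Lemma~\ref{lem:fill} with deterministic error bounds. That lemma holds for every such sequence, so its conclusions are uniform on $A_\ell$. Sample $X'$ accordingly, independently of everything else given $N(X^\zeta)$. Then
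\begin{equation}\label{eq:comp}
\E\big[1_{A_\ell}\Ent(\varpi|\pi_\zeta)\big]\le\Big(\sum_k|D_k|\cS(Q_k)+S+C\delta+o(1)\Big)\ell^3+\E\big[1_{A_\ell}(H(X')-H(X^\zeta))\big].
\end{equation}

By convexity, the left side is at least $\mathbb P(A_\ell)\Ent(\operatorname{law}(X^\zeta|A_\ell)|\pi_\zeta)$. Tile the cube on which $\zeta_\ell=1$ by cubes of a fixed size. On each of them, the conditioned law differs from $Q$ by at most $\mathbb P(A_\ell^c)$ in total variation. By superadditivity and lower semicontinuity, the lower limit of the left side, divided by $\ell^3$, is at least $(1-\delta)(\cS(Q)+S)$.

For the right side, put $\sigma=\varrho[X']-\varrho[X^\zeta]$. The two lemmas give
\[
\sigma=\div\Xi+g,\qquad\Xi=E'-\sum_k\zeta_{k,\ell}^*Y-\zeta_\ell E^\circ,\qquad\int g=0,\qquad\E[1_{A_\ell}\|g\|_*^2]\le(C\delta+o(1))\ell^3 .
\]
The Coulomb part of $H(X')-H(X^\zeta)$ is $\int\phi\sigma+\frac12\|\sigma\|_{\dot H^{-1}}^2$. By \eqref{eq:dual}, it is at most
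\[
\frac12\int_{\Lambda_\ell}\big(|E^\circ+Y+\Xi|^2-|E^\circ+Y|^2\big)+C\|g\|_*\big(\|g\|_*+\|\Xi\|_2+\|E^\circ+Y\|_{L^2(3\Lambda_\ell)}\big).
\]
On $\Lambda_\ell$, the field $E^\circ+Y+\Xi-E'$ has mean squared $L^2$ norm at most $C\delta\ell^3$. The mean $W$-energy between $X'$ and $X\setminus X^\zeta$ is at most $(C\delta+o(1))\ell^3$, since $X'$ has bounded intensity. The removed $W$-energy is at least that of the cube on which $\zeta_\ell=1$. We apply the $L^1$ ergodic theorem to the negative terms and use that $E^\circ$ is centred. This gives
\[
\limsup_{\ell\to\infty}\frac{\E[1_{A_\ell}(H(X')-H(X^\zeta))]}{\ell^3}\le\sum_k|D_k|\cU(Q_k)-\cU(Q)-\frac{|Y|^2}2+C\sqrt\delta .
\]
Insert both estimates in \eqref{eq:comp}, let $\delta\to0$, and optimize over the convex combination. We obtain
\[
(\cU+\cS)(Q)+\tfrac12|Y|^2\le f(n)\le(\cU+\cS)(Q).
\]
This proves the first two assertions.

\smallskip
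\emph{Step 3: the virial identity} (compare \cite{Va} for finite-range forces). Let $A=e^{t\Omega}$, where $\Omega$ is a $3\times3$ matrix, and let $Q^A$ be the law of $AX$. A change of variables gives
\[
\det A\;\cS(Q^A)=\cS(Q)-t|n|_1\operatorname{tr}\Omega .
\]
Put $\chi_t=\chi(A^{-1}\cdot)/\det A$ and $h_t(y)=\int_0^t\chi_s(y)\,\Omega y\,\dd s$, so that $\div h_t=\chi-\chi_t$. The stationary field
\[
\frac{AE^\circ(A^{-1}y)}{\det A}+\sum_iq_ih_t(y-Ax_i)
\]
has divergence $\varrho[AX]$, so its energy bounds the Coulomb energy of $Q^A$. We expand this energy and the $W$-energy at $t=0$, using $|x||\na W|\lesssim1+W$ for domination. The result is
\[
\det A\;f\Big(\frac n{\det A}\Big)\le\det A\;(\cU+\cS)(Q^A)\le f(n)-t\,\Omega:\big(\mathcal T(Q)+|n|_1I\big)+o(t).
\]
Taking $\Omega$ traceless and both signs of $t$ shows that $\mathcal T(Q)+|n|_1I=pI$ for a scalar $p$. Taking $\Omega=I/3$ gives $sf(n/s)\le f(n)-p(s-1)+o(s-1)$. The function $s\mapsto sf(n/s)$ is convex, so it is differentiable at $1$, with derivative $-p$.
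\end{proof}

\section{Proof of Theorem~\ref{thm:1}}\label{sec3}

The assumption $f=f_0$ is not used before Section~\ref{sec:concl}. Until then we only suppose that $\sH_L(0)$ is bounded above. We write $\cE=E+\Ec$, $\mathcal R=(r^2\Delta)^\kappa$ and $\cK=\frac12(\|\mathcal RE\|_2^2+\|\mathcal RB\|_2^2)$. Since $E$ and $\Ec$ are orthogonal,
\[
\En=\sum_i\frac{m_i}2|v_i|^2+\sum_{i<j}W(x_{ij})+\frac12\int_{\T_L}(|\cE|^2+|B|^2)+\cK .
\]
A term bounded by $o(1)(L^3+\En)$ will be called \emph{negligible}.

\subsection{The momentum balance}

Let $\mathcal L$ denote differentiation along \eqref{eq:ODE}.

\begin{lem}\label{lem:mom}
Let $u$ be a smooth field on $\T^3$, and let $\psi=u(\cdot/L)$. Up to negligible terms,
\begin{align}
\mathcal P_u&=\sum_im_i\psi(x_i)\cdot v_i+\int_{\T_L}\psi\cdot(\cE\times B+\mathcal RE\times\mathcal RB),\label{eq:P1}\\
L\,\mathcal L\mathcal P_u&=\sum_im_i\na u\Big(\frac{x_i}L\Big):v_i\otimes v_i+\int_{\T_L}\na u\Big(\frac zL\Big):\mathsf T\circ\tau_z\,\dd z+O(\cK).\label{eq:P2}
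\end{align}
\end{lem}

\begin{proof}
We have $r^l\|\na^l(E,B)\|_2\lesssim\En^{1/2}$ for $l\le2\kappa$, and $r\to\infty$. Since $K\le1$, the $\ell^2$ norm of the suprema of $\na^l(E,B)$ over unit cubes obeys the same bound.

The difference $\Ep-\Ec$ is a sum of odd, integrable, compactly supported kernels centred at the particles. By \eqref{eq:ss}, its pairing with $E$ or $B$, times a smooth function of $y/L$, is $O(r^{-1})(L^3+\En)$. The same bound holds for the contribution of $E$ to the second term of $\mathsf T$. Integrating $\mathcal R$ by parts now gives \eqref{eq:P1}, because each derivative falling on $\psi$ gains a factor $r/L$.

Set $D=\mathcal AE+\Ep$, and let $\Pi_\perp$ be the projection onto all divergence-free fields. Then
\[
\div D=\sum_iq_i\delta_{x_i},\qquad\mathcal LD=\curl\mathcal AB-j+(\Pi_\perp-\Pi)j .
\]
The term $-j\times B$ in $\mathcal L(D\times B)$ cancels the magnetic force on the particles exactly. Therefore
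\begin{equation}\label{eq:LP}
\begin{aligned}
\mathcal L\mathcal P_u={}&\sum_im_i\na\psi(x_i):v_i\otimes v_i-\sum_i\psi(x_i)\cdot\na_{x_i}U+\int j\cdot(\Pi_\perp-\Pi)(B\times\psi)\\
&+\int\psi\cdot\big((\curl\mathcal AB)\times B+(\div D)E-D\times\curl E\big).
\end{aligned}
\end{equation}
The second term is given by \eqref{eq:force} with the field $\Ec$, and we expand $\psi$ to first order there. For the third term, the Cauchy--Schwarz inequality in Fourier variables and \eqref{eq:scal} give
\[
\|(\Pi_\perp-\Pi)(B\times\psi)\|_\infty\lesssim K^{3/2-2\kappa}\|\Delta^\kappa(B\times\psi)\|_2\lesssim L^{-3}\En^{1/2}.
\]
Since $\sum_i|v_i|\lesssim L^{3/2}\En^{1/2}$, that term is $O(L^{-3/2}\En)$.

In the last line of \eqref{eq:LP}, write $\mathcal A=1+\mathcal R^2$. The terms without $\mathcal R$ equal
\[
\int\na\psi:\big(\mathsf M(E,B)+(E\cdot\Ep)I-E\otimes\Ep-\Ep\otimes E\big).
\]
After replacing $\Ep$ by $\Ec$, they complete $\mathsf M(\Ec,0)$ to $\mathsf M(\cE,B)$. The remaining terms equal
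\[
\int\mathcal RB\cdot\mathcal R\big(\psi\cdot\na B+B\div\psi-B\cdot\na\psi\big)-\int\mathcal RE\cdot\mathcal R\big(\psi\cdot\na E+(\na\psi)^{\mathsf t}E\big).
\]
Commute $\mathcal R$ with $\psi\cdot\na$ and integrate the leading terms by parts. The result is $O(L^{-1})(\cK+\En r/L)$, which proves \eqref{eq:P2}.
\end{proof}

\subsection{The modulated free energy and its derivative}

Let $F^X$ be the law of the configuration $X$. Let $\mathcal I$ be the mean conditional entropy of the velocities given $X$, relative to independent Gaussians of mean $u(t,x_i/L)$ and covariance $m_i^{-1}I$. Let $\mathcal J$ be the mean conditional entropy of the fields given the particles, relative to the Gaussian factor of $\nu$, minus the mean field energy. Set
\[
\Gamma(\cE,B)=\tfrac12|\cE-\me|^2+\tfrac12|B-\mb|^2-u\cdot(\cE-\me)\times(B-\mb).
\]
This is coercive because $|u|<1$. By Ohm's law, it equals $\frac12(|\cE|^2+|B|^2+|\mb|^2-|\me|^2)-u\cdot\cE\times B-\mh\cdot B$. The chain rule for entropy and \eqref{eq:P1} give, up to the mean of a negligible term,
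\begin{equation}\label{eq:split}
\begin{aligned}
L^3\sH_L={}&\Ent(F^X|\pi)-SL^3+\mathcal I+\mathcal J+L^3\int_{\T^3}P\\
&+\E\bigg[\sum_{i<j}W(x_{ij})-\sum_i\mu_{a_i}+\int_{\T_L}\Gamma(\cE,B)+\cK-\int_{\T_L}u\cdot\mathcal RE\times\mathcal RB\bigg].
\end{aligned}
\end{equation}
Here and below, macroscopic functions are evaluated at the rescaled positions.

We repeatedly use the entropy inequality $\E_Fg\le\Ent(F|F')+\log\E_{F'}e^g$. It gives $\mathcal I\ge\frac14\E\sum_im_i|v_i-u|^2-CN$. Since $\dim\mathcal V=o(L^3)$, it also gives $\mathcal J\ge-\eps\E\En-o(L^3)$ for each $\eps>0$. Hence \eqref{eq:split} implies $\E\En\lesssim L^3$ at time $0$, and then $\cF(F_0)\lesssim L^3$.

Let $R_{ij}$ be the operator that resamples $v_i-v_j$. It is a conditional expectation under $\nu$. With $h_s=\dd F_s/\dd\nu$, we have
\begin{equation}\label{eq:diss}
\cF(F_s)+\theta\int_0^s\sum_{i<j}\int w(x_{ij})\,h_{s'}\log\frac{h_{s'}}{R_{ij}h_{s'}}\,\dd\nu\,\dd s'\le\cF(F_0).
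\end{equation}
Indeed, the flow preserves $\nu$, and the jump generator is bounded for fixed $L$. If $h_0$ is bounded above and below, differentiate the entropy along the flow and use the convexity bound $\int(Rh-h)\log h\le-\int h\log(h/Rh)$. The general case follows by approximation and lower semicontinuity.

The entropy inequality gives $\cF\ge\frac12\E\En-CL^3$. Thus $\E\En\lesssim L^3$ and $|\sH_L|\lesssim1$ uniformly in time, and the dissipation term in \eqref{eq:diss} is $O(L^3)$. By \eqref{eq:ss}, we also have $\E\sum_{i<j}w(x_{ij})(1+|x_{ij}|^2)\lesssim L^3$. Apply Pinsker's inequality and the entropy inequality conditionally on all variables except $v_i-v_j$. Since $\theta L\to\infty$, we obtain
\begin{equation}\label{eq:noise}
\int_0^T\sum_{i<j}\int w(x_{ij})|h_{Lt}-R_{ij}h_{Lt}|\,\dd\nu\,\dd t=o(L^3),\qquad
\int_0^T\E\sum_{i<j}w(x_{ij})|x_{ij}||v_i-v_j|\,\dd t\lesssim L^3 .
\end{equation}

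We now differentiate the expectation in \eqref{eq:H}. Because the thermostat conserves momentum, it contributes at most $C\theta\,\E\sum_{i<j}w(x_{ij})|x_{ij}||v_i-v_j|$, whose time integral is $o(L^3)$. Write $\tilde v_i=v_i-u(t,x_i/L)$ and $D_t=\pa_t+u\cdot\na$. By \eqref{eq:diss} and Lemma~\ref{lem:mom}, uniformly in $t$,
\begin{equation}\label{eq:dH}
\sH_L(t)\le\sH_L(0)+\int_0^t\big(I_1+I_2+CL^{-3}\E\cK\big)\dd t'+o(1),
\end{equation}
where the uniformly bounded functions $I_1,I_2$ are
\begin{align*}
I_1&=-\frac1{L^3}\E\sum_i\Big(m_i\na u:\tilde v_i\otimes\tilde v_i+\tilde v_i\cdot(m_iD_tu+\na\mu_{a_i})+D_t\mu_{a_i}\Big)+\int_{\T^3}\big(n\cdot D_t\mu+P\div u\big),\\
I_2&=-\frac1{L^3}\E\int_{\T_L}\Big(\pa_tu\cdot\cE\times B+\na u:\mathsf T\circ\tau_z+\pa_t\mh\cdot B-\curl\mh\cdot\cE\Big)\dd z+\frac{\dd}{\dd t}\int_{\T^3}\frac{|\mb|^2-|\me|^2}2 .
\end{align*}
We used $\dd P=n\cdot\dd\mu$ in $I_1$, and the fact that $\Ec$ is a gradient in $I_2$.

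\subsection{Local limits}\label{sec:local}

Let $\varsigma_L$ be probability measures on $[0,T]$. Sample $t$ from $\varsigma_L$ and $x$ uniformly in $\T^3$. Let $\omega=(X,v,\cE,B)$ be the system at time $Lt$, seen from the point $Lx$. We write $\langle\cdot\rangle_L$ for expectation with respect to $(t,x,\omega)$. Configurations carry the topology of local weak convergence, and fields that of locally uniform convergence.

The energy bound and \eqref{eq:ss} control the local kinetic energy and the square of the local particle number. They also control all derivatives of $\cE$ and $B$ in $L^2$. The laws are therefore tight, and we pass to a subsequence with limit $\langle\cdot\rangle$. Given $(t,x)$, the limit is stationary. It has finite energy, so its particles are distinct. It satisfies $\div\cE=\varrho$. Since $r\to\infty$, it also satisfies $\curl\cE=0$, and $B=\hat B$ is constant in space.

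Given the translation-invariant $\sigma$-field, the law of $X$ is a state $Q$. By the ergodic theorem, $Q$ is a function of $X$, and even of the part of $X$ outside any bounded set. Moreover $\cE=E^\circ+\hat E$ with $\hat E$ invariant. Put
\[
\hat n=n(Q),\qquad\delta n=\hat n-n,\qquad\delta E=\hat E-\me,\qquad\delta B=\hat B-\mb,\qquad\Theta=(\cU+\cS)(Q)-f_0(n)-\mu\cdot\delta n .
\]
Along a further subsequence, define the defect
\[
\mathfrak d=\lim_L\frac1{L^3}\int(\mathcal I+\E\cK)\,\dd\varsigma_L+\Big(\lim_L\langle\mathfrak e\rangle_L-\langle\mathfrak e\rangle\Big).
\]
Both terms are nonnegative.

\begin{lem}\label{lem:low}
With $c=(1-\|u\|_\infty)/2$,
\[
\langle\Theta\rangle+c\big\langle|\delta E|^2+|\delta B|^2\big\rangle+c\,\mathfrak d\le\liminf_{L\to\infty}\int\sH_L\,\dd\varsigma_L .
\]
\end{lem}

\begin{proof}
Divide \eqref{eq:split} by $L^3$ and integrate in $t$. We have $\mathcal J\ge-o(L^3)$, and the last two terms add up to at least $c\cK$. By superadditivity, convexity and lower semicontinuity, the lower limit of the positional entropy is at least the value of $\cS$ at the limiting law of $X$. This is at least $\langle\cS(Q)\rangle$.

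The function $\Gamma(\cE(0),B(0))+\frac12\sum_{i\ne j}\chi(x_i)W(x_{ij})-c\,\mathfrak e$ is bounded below and lower semicontinuous, so Fatou's lemma applies to it. Finally, $E^\circ$ has conditional mean zero, so $\langle\Gamma(\cE(0),\hat B)\rangle=\frac12\langle|E^\circ(0)|^2\rangle+\langle\Gamma(\hat E,\hat B)\rangle$.
\end{proof}

\subsection{Local equilibrium and Ohm's law}

In this subsection, $\varsigma_L$ is the uniform measure on a fixed interval $[0,t_*]$. Following the scheme of \cite{OVY}, we use the noise to identify the law of the velocities, and the Hamiltonian dynamics to identify that of the positions. Set $\hat\rho=\sum_am_a\hat n_a$.

\begin{lem}\label{lem:vel}
There is an invariant random vector $\hat u$ with the following property. Given $(t,x,X,\cE,B,\hat u)$, the velocities are independent Gaussians of mean $\hat u$ and covariances $m_i^{-1}I$. Moreover, with $\delta u=\hat u-u$,
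\begin{equation}\label{eq:kin}
\langle\hat\rho|\delta u|^2\rangle\le4\mathfrak d,\qquad
\lim_{M\to\infty}\limsup_{L\to\infty}\frac1{L^3}\int\E\sum_im_i|\tilde v_i|^21_{|\tilde v_i|>M}\,\dd\varsigma_L\le4\mathfrak d .
\end{equation}
\end{lem}

\begin{proof}
Let $\Phi$ be a bounded continuous local function of $(t,x,\omega)$ and of a pair of particles. Suppose that it vanishes when the local particle number is large. The first estimate in \eqref{eq:noise} gives $\langle\sum_{i\ne j}w(x_{ij})(R_{ij}-1)\Phi\rangle=0$. Since $w>0$, the law of the velocities given $(t,x,X,\cE,B)$ is invariant under every $R_{ij}$.

For a finitely supported sequence $\xi$, consider the conditional expectation of $\exp(i\sum_k\xi_k\cdot v_k)$, multiplied by $\exp(\sum_k|\xi_k|^2/2m_k)$. Invariance under $R_{ij}$ means that this quantity depends on $(\xi_i,\xi_j)$ only through $\xi_i+\xi_j$. It therefore depends only on $\sum_k\xi_k$.

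If $X$ is nonempty, it is infinite. The difference between two mass-weighted averages of velocities over large finite sets is then a centred Gaussian of small variance. These averages thus converge in probability to an invariant vector $\hat u$. The formula for the characteristic function shows that the $v_k-\hat u$ have the stated law and are independent of $\hat u$. If $X$ is empty, we set $\hat u=u$.

For the first bound in \eqref{eq:kin}, apply the entropy inequality to the sum of $|\sum m_i\tilde v_i|^2/(4\sum m_i)$ over disjoint cubes of side $\ell$. Under the reference law of $\mathcal I$, these variables are independent and have exponential moments at most $2^{3/2}$. Average over translations and let $L\to\infty$. Fatou's lemma and Jensen's inequality give $\frac14\langle\hat\rho|\delta u|^2\rangle\le\mathfrak d+C\ell^{-3}$, and we let $\ell\to\infty$. The second bound is the entropy inequality applied to $\frac14\sum_im_i|\tilde v_i|^21_{|\tilde v_i|>M}$.
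\end{proof}

\begin{lem}\label{lem:ohm}
Let $Y=\hat E+\hat u\times\hat B$. Almost surely on $\{\hat n\ne0\}$,
\[
\langle Y\,|\,t,x,\hat B,Q\rangle=0,\qquad\mathcal T(Q)+|\hat n|_1I=p(\hat n)I .
\]
\end{lem}

\begin{proof}
Fix an admissible pair $(\alpha,\psi)$ and a smooth function $\beta(t,x,B(0))$ with compact support. Take $R$ so large that $\vartheta_R=1$ near $\supp\psi$. Let $c_M$ be the cutoff of a ball containing all points within the range of $W$ from $\supp\vartheta_R$. Let $g:\R^3\to\R^3$ be smooth, odd and bounded, with $|\na g|\le1$. Consider the bounded local observable
\[
O=\alpha\,c_M\sum_{i,j}m_im_j\vartheta_R(x_j)\,\psi(x_i)\cdot g(v_i-v_j).
\]

Apply Dynkin's formula to $\beta O$ over the microscopic time $Lt_*$. The boundary terms and $\pa_t\beta$ contribute $O(1/L)$, the thermostat $O(\theta)$, and the variation of $B(0)$ contributes $O(1/r)$. Hence $\langle\beta\mathcal LO\rangle_L\to0$. In $\mathcal LO$, we may replace $E(x_i)$ by $\chi*E(x_i)$ and $B(x_i)$ by $B(0)$ at a cost $O(1/r)$, because $c_M$ bounds the number of forces that occur. After this replacement, $\beta\mathcal LO$ is continuous. It is bounded by a constant times $1+\sup|\cE|+\sum|v_i|$, with the supremum and the sum taken over a fixed ball. This quantity is bounded in $L^{4/3}$, so $\langle\beta\mathcal LO\rangle=0$.

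Now average over the Gaussian velocities. Since $g$ is odd, $\hat u$ disappears from the transport term. Letting $g$ tend to the identity, we obtain
\begin{equation}\label{eq:ibp}
\Big\langle\beta\sum_i\big(\div_{x_i}A_i+A_i\cdot(F_i^\circ+q_iY)\big)\Big\rangle=0,\qquad A_i=\alpha\,c_M\big(M_R\psi(x_i)-\Psi\vartheta_R(x_i)\big),
\end{equation}
where $M_R=\sum_jm_j\vartheta_R(x_j)$ and $\Psi=\sum_jm_j\psi(x_j)$.

By admissibility, $\alpha\Psi$ is bounded, and both $\beta I_Y(\alpha,\psi)$ and $\beta|\alpha\Psi||Y|$ are square integrable. By \eqref{eq:force}, $\sum_i\vartheta_R(x_i)F_i^\circ$ has $L^1$ norm $O(R^2)$. We can thus let $M\to\infty$ in \eqref{eq:ibp}. The derivative of $c_M$ along $\psi$ vanishes on the support of $\alpha$ for large $M$, and its derivative along $\vartheta_R$ tends to zero in $L^1$ by \eqref{eq:cM}. This yields
\[
\langle\beta M_RI_Y(\alpha,\psi)\rangle=\Big\langle\beta\,\alpha\Psi\cdot Y\sum_iq_i\vartheta_R(x_i)\Big\rangle+O(R^2).
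\]
Divide by $R^3$ and use the $L^2$ ergodic theorem. Since $q\cdot\hat n=0$, we get $\langle\beta\hat\rho\,I_Y(\alpha,\psi)\rangle=0$.

As in the proof of Proposition~\ref{prop:eq}, we may insert any bounded function of the configuration outside $\supp\psi$, and hence any bounded function of $Q$. Given all the invariant variables, $X$ has law $Q$. Also, $I_Y$ is affine in $Y$. Therefore, almost surely on $\{\hat n\ne0\}$,
\[
\E_QI_{\bar Y}(\alpha,\psi)=0,\qquad\bar Y=\langle Y\,|\,t,x,\hat B,Q\rangle .
\]
The conditional mean $\bar Y$ is defined because $\langle\hat\rho|\hat u|^2\rangle<\infty$. The identity holds simultaneously for a countable family of admissible pairs, and then for all of them by approximation. Proposition~\ref{prop:eq} concludes the proof.
\end{proof}

We can now pass to the limit in $I_1+I_2$. The loss in the kinetic term is controlled by \eqref{eq:kin}. The losses in $\mathsf T$ and $\cE\times B$ are at most $C\mathfrak d$, by \eqref{eq:T} and Fatou's lemma. The conditional mean of $\mathsf T$ is $\mathcal T(Q)+\mathsf M(\hat E,\hat B)$. The continuity equations give $\delta n\cdot D_t\mu=-(\na_nP\cdot\delta n)\div u$. With the convention $p(0)=0$, we obtain
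\begin{equation}\label{eq:lim}
\limsup_{L\to\infty}\int\big(I_1+I_2+CL^{-3}\E\cK\big)\dd\varsigma_L\le\langle J_1+J_2\rangle+C\mathfrak d,
\end{equation}
where
\begin{align*}
J_1&=-\hat\rho\,\na u:\delta u\otimes\delta u-\delta u\cdot\sum_a\hat n_a(m_aD_tu+\na\mu_a)-\big(p(\hat n)-P(n)-\na_nP\cdot\delta n\big)\div u,\\
J_2&=-\pa_tu\cdot\hat E\times\hat B-\na u:\mathsf M(\hat E,\hat B)-\pa_t\mh\cdot\hat B+\curl\mh\cdot\hat E+\tfrac12\pa_t(|\mb|^2-|\me|^2).
\end{align*}

Let $\mathbf j=\curl\mb-\pa_t\me-u\div\me$ be the conduction current of the fluid solution. The last line of \eqref{eq:MHD} gives $\pa_t(\me\times\mb)+\div\mathsf M(\me,\mb)=-\mathbf j\times\mb$. The momentum equation therefore reads
\begin{equation}\label{eq:lor}
\sum_an_a(m_aD_tu+\na\mu_a)=\mathbf j\times\mb .
\end{equation}

We expand $J_2$ as a polynomial of degree two in $(\delta E,\delta B)$. After integration by parts, the integral over $\T^3$ of its constant term is
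\[
-\frac{\dd}{\dd t}\int\frac{|\me|^2+|\mb|^2}2-\int u\cdot\mathbf j\times\mb=\int\mathbf j\cdot(\me+u\times\mb)=0 .
\]
Using $u\cdot\me=0$ and Faraday's law, the coefficients of $\delta E$ and $\delta B$ are respectively
\begin{align*}
\pa_tu\times\mb-\me\div u+(\na u+\na u^{\mathsf t})\me+\curl\mh&=\mathbf j,\\
-\pa_tu\times\me-\mb\div u+(\na u+\na u^{\mathsf t})\mb-\pa_t\mh&=\na(u\cdot\mb)-u\times\mathbf j .
\end{align*}
The gradient does not contribute, since $B$ and $\mb$ are divergence-free. Thus
\begin{equation}\label{eq:J2}
\langle J_2\rangle\le\langle\mathbf j\cdot(\delta E+u\times\delta B)\rangle+C\big\langle|\delta E|^2+|\delta B|^2\big\rangle .
\end{equation}

\subsection{Conclusion}\label{sec:concl}

Assume now that $f=f_0$ on $\mathcal O$. Choose $d>0$ such that the closed $2d$-neighbourhood in $q^\perp$ of the range of $n$ lies in $\mathcal O$. We have $\Theta\ge f(\hat n)-f_0(n)-\mu\cdot\delta n$, the function $f$ is convex, and $\cS\ge-S$. Hence
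\begin{equation}\label{eq:coer}
|\delta n|^2\lesssim\Theta\quad\text{if }|\delta n|\le d,\qquad1+|\hat n|_1+\cU(Q)\lesssim\Theta\quad\text{if }|\delta n|>d .
\end{equation}
Put $\mathcal X=\Theta+\hat\rho|\delta u|^2+|\delta E|^2+|\delta B|^2$ and $J=J_1+\mathbf j\cdot(\delta E+u\times\delta B)$.

On $\{|\delta n|>d\}$, \eqref{eq:T} gives $|p(\hat n)|\lesssim1+|\hat n|_1+\cU(Q)$, so $|J|\lesssim\mathcal X$. On $\{|\delta n|\le d\}$, we have $p(\hat n)=P(\hat n)$ and $\hat\rho\gtrsim1$. There, \eqref{eq:lor} gives
\[
J=\mathbf j\cdot(\delta E+u\times\delta B+\delta u\times\mb)+O(\mathcal X)=\mathbf j\cdot Y+O(\mathcal X).
\]
The event $\{|\delta n|\le d\}$ and the vector $\mathbf j$ depend only on $(t,x,Q)$. By Lemma~\ref{lem:ohm}, the term $\mathbf j\cdot Y$ has mean zero on this event. Together with \eqref{eq:J2}, \eqref{eq:kin} and Lemma~\ref{lem:low}, this shows that the right side of \eqref{eq:lim} is at most $C\liminf_L\int\sH_L\,\dd\varsigma_L$.

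Every sequence $L\to\infty$ has a subsequence to which this argument applies. Let $\bar{\sH}(t)=\limsup_L\sH_L(t)$. By \eqref{eq:dH} and Fatou's lemma, whenever $t_L\to t_*$,
\begin{equation}\label{eq:gron}
\limsup_{L\to\infty}\sH_L(t_L)\le\bar{\sH}(0)+C\int_0^{t_*}\bar{\sH}(t)\,\dd t .
\end{equation}
Taking $t_L=t_*$, Gronwall's lemma gives $\bar{\sH}\le0$. Then \eqref{eq:gron} gives $\limsup_L\sup_t\sH_L(t)\le0$.

Finally, apply Lemma~\ref{lem:low} with $\varsigma_L=\delta_{t_L}$, for arbitrary times $t_L$. By \eqref{eq:coer}, $\sH_L(t_L)\to0$, and every local limit satisfies $\delta n=0$, $\delta E=\delta B=0$ and $\mathfrak d=0$.

In $\mathrm{Err}_L$, replace $E+\Ep$ by $\cE$. Then replace the empirical densities and $\cE$ by their averages over cubes of side $\ell$. These changes cost $o(1)$ as $L\to\infty$. Letting $L\to\infty$ and then $\ell\to\infty$, the corresponding terms are bounded in mean by $C\|\varphi\|_\infty\langle|\delta n|+|\delta E|\rangle$. For the momentum, the entropy inequality gives
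\[
\E\Big|L^{-3}\sum_i\varphi(x_i/L)\,m_i\tilde v_i\Big|\lesssim\|\varphi\|_\infty\big(L^{-3}(\mathcal I+1)\big)^{1/2}.
\]
For the magnetic field, $\limsup_L\langle|B(0)-\mb|^2\rangle_L\le\langle|\delta B|^2\rangle+2\mathfrak d$. Hence $\E\,\mathrm{Err}_L(t_L,\varphi)\to0$, and the theorem is proved.\qed

\section{Proof of Theorem~\ref{thm:2}}\label{sec4}

Only Section~\ref{sec:concl} needs to be modified. The convex function $\hat n\mapsto f(\hat n)-f_0(n)-\mu\cdot\delta n$ is at most $\eta$ at $n$, and at least $c'|\delta n|^2-\eta$ for $|\delta n|\le d$, where $c'>0$. If $\eta_0$ is small compared with $c'd^2$, then \eqref{eq:coer} holds with $\Theta+\eta$ in place of $\Theta$.

For $|\delta n|\le d$, the derivative defining $p(\hat n)$ lies between the left and right difference quotients of the convex function $s\mapsto sf(\hat n/s)$. Taking steps of size $\sqrt\eta$ gives $|p(\hat n)-P(\hat n)|\lesssim\sqrt\eta$. Thus \eqref{eq:gron} holds with an additional term $C\sqrt\eta$, and $\limsup_L\sup_t\sH_L(t)\lesssim\sqrt\eta$. Lemma~\ref{lem:low} then gives $\liminf_L\inf_t\sH_L(t)\ge-\eta$ and
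\[
\big\langle\Theta+\eta+|\delta E|^2+|\delta B|^2\big\rangle+\mathfrak d\lesssim\sqrt\eta
\]
for every local limit. The last paragraph of Section~\ref{sec:concl} yields the bound on $\mathrm{Err}_L$.

In these limiting estimates, the interaction enters the constants only through $C_0$ and $R_0$ in \eqref{eq:T}. Under the scaling by $\lambda$ we keep the same $\chi$, so $W$ becomes $\lambda W$. By \eqref{eq:ss}, $\lambda$ times the square of a local particle number is bounded by a constant times one plus the local energy, uniformly in $\lambda\le1$. Hence \eqref{eq:T} is uniform in $\lambda$.

Finally, every state satisfies $\cU\ge0$ and $\cS(Q)\ge\sum_an_a(Q)(\log n_a(Q)-1)$. The Poisson process gives equality in the second bound and has $\cU=O(\lambda)$. The linear shift made after \eqref{eq:U} is also $O(\lambda)$. Therefore $f=\sum_an_a(\log n_a-1)+O(\lambda)$ on bounded sets.\qed

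\section{Proof of Proposition~\ref{prop:init}}\label{sec5}

All macroscopic functions are taken at $t=0$. Let $\me^\parallel$ be the gradient part of $\me$. Divide $\T^3$ into small cubes. In each of them, choose a nearly optimal combination in \eqref{eq:fvar} for the average of $n$, and realize its weights by slabs. This gives boxes $D_k$ and states $Q_k$. By Jensen's inequality, $\sum_k|D_k|(\cU+\cS)(Q_k)$ exceeds $\int f(n)$ by an arbitrarily small amount at most. Let $Y_k$ be the average of $\me^\parallel$ over $D_k$.

Apply Lemma~\ref{lem:fill} with $\ell=L$, $\zeta=1$ and $N^\ell=(N_a)$, and regard $X'$ as a configuration on $\T_L$. The projection onto gradients is a contraction in $L^2(\T_L)$. By \eqref{eq:dual},
\[
\|\Ec-\me^\parallel(\cdot/L)\|_2\le\|E'\|_2+\Big\|\sum_k\zeta^*_{k,L}Y_k-\me^\parallel(\cdot/L)\Big\|_2+C\Big\|\varrho[X']-\div\Big(E'+\sum_k\zeta_{k,L}^*Y_k\Big)\Big\|_* .
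\]

Given $X'$, take independent Maxwellian velocities with means $u(x_i/L)$, so that $\mathcal I=0$. Independently, take for $(E,B)$ the Gaussian factor of $\nu$, translated by $(\Pi[\me(\cdot/L)],\Pi[\mb(\cdot/L)])$. Since $\dim\mathcal V=o(L^3)$, $r/L\to0$ and $KL\to\infty$, the quantities
\[
\mathcal J,\qquad\E\cK,\qquad\E\|B-\mb(\cdot/L)\|_2^2,\qquad\E\|E-(\me-\me^\parallel)(\cdot/L)\|_2^2
\]
are all $o(L^3)$. Insert these bounds and those of Lemma~\ref{lem:fill} in \eqref{eq:split}. Let $L\to\infty$, then $\delta\to0$, and then refine the partition. A diagonal choice gives
\[
\limsup_{L\to\infty}\sH_L(0)\le\int_{\T^3}\big(f(n)-\mu\cdot n+P\big)=\int_{\T^3}(f-f_0)(n).
\]

It remains to identify \eqref{eq:fvar} with \eqref{eq:f}. By the Gibbs variational principle, minus the logarithm in \eqref{eq:f} is the minimum of $\Ent(F^X|\pi)-SL^3+\E U$ over laws with the given particle numbers. The construction above, with $n$ constant and $Y_k=0$, bounds this minimum by $(f(n)+o(1))L^3$. Conversely, take a local limit of the minimizers, with $E=B=0$. The semicontinuity argument of Lemma~\ref{lem:low} gives the lower bound $\langle(\cU+\cS)(Q)\rangle\ge\langle f(\hat n)\rangle\ge f(n)$ per unit volume. This completes the proof.\qed

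\begin{thebibliography}{99}

\bibitem{AS} D.~Ars\'enio and L.~Saint-Raymond. \emph{From the Vlasov--Maxwell--Boltzmann system to incompressible viscous electro-magneto-hydrodynamics, Vol.~1}. European Mathematical Society, 2019.

\bibitem{Br} Y.~Brenier. Convergence of the Vlasov--Poisson system to the incompressible Euler equations. \emph{Comm. Partial Differential Equations} 25 (2000), 737--754.

\bibitem{BMP} Y.~Brenier, N.~Mauser and M.~Puel. Incompressible Euler and e-MHD as scaling limits of the Vlasov--Maxwell system. \emph{Commun. Math. Sci.} 1 (2003), 437--447.

\bibitem{BF} D.~Brydges and P.~Federbush. Debye screening. \emph{Comm. Math. Phys.} 73 (1980), 197--246.

\bibitem{DJ} M.~Duerinckx and P.-E.~Jabin. A duality method for mean-field limits with singular interactions: the 2D Vlasov--Poisson equation and fluctuations. arXiv:2608.04104.

\bibitem{GZ} H.-O.~Georgii and H.~Zessin. Large deviations and the maximum entropy principle for marked point random fields. \emph{Probab. Theory Related Fields} 96 (1993), 177--204.

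\bibitem{Go} T.~Gombosi, G.~T\'oth, D.~De Zeeuw, K.~Hansen, K.~Kabin and K.~Powell. Semirelativistic magnetohydrodynamics and physics-based convergence acceleration. \emph{J. Comput. Phys.} 177 (2002), 176--205.

\bibitem{HI} D.~Han-Kwan and M.~Iacobelli. From Newton's second law to Euler's equations of perfect fluids. \emph{Proc. Amer. Math. Soc.} 149 (2021), 3045--3061.

\bibitem{HL} Z.~He and Z.~Lin. The mean-field limit for the three-dimensional Coulomb system with independent initial data. arXiv:2612.42283.

\bibitem{JM} J.~Jang and N.~Masmoudi. Derivation of Ohm's law from the kinetic equations. \emph{SIAM J. Math. Anal.} 44 (2012), 3649--3669.

\bibitem{LS} T.~Lebl\'e and S.~Serfaty. Large deviation principle for empirical fields of Log and Riesz gases. \emph{Invent. Math.} 210 (2017), 645--757.

\bibitem{LL} E.~Lieb and J.~Lebowitz. The constitution of matter: existence of thermodynamics for systems composed of electrons and nuclei. \emph{Adv. Math.} 9 (1972), 316--398.

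\bibitem{Lo} C.~P.~Lowe. An alternative approach to dissipative particle dynamics. \emph{Europhys. Lett.} 47 (1999), 145--151.

\bibitem{OVY} S.~Olla, S.~R.~S.~Varadhan and H.-T.~Yau. Hydrodynamical limit for a Hamiltonian system with weak noise. \emph{Comm. Math. Phys.} 155 (1993), 523--560.

\bibitem{Se} S.~Serfaty. Mean field limit for Coulomb-type flows. With an appendix by M.~Duerinckx and S.~Serfaty. \emph{Duke Math. J.} 169 (2020), 2887--2935.

\bibitem{Sp} H.~Spohn. \emph{Dynamics of charged particles and their radiation field}. Cambridge University Press, 2004.

\bibitem{Va} S.~R.~S.~Varadhan. Scaling limits for interacting diffusions. \emph{Comm. Math. Phys.} 135 (1991), 313--353.

\bibitem{Yau} H.-T.~Yau. Relative entropy and hydrodynamics of Ginzburg--Landau models. \emph{Lett. Math. Phys.} 22 (1991), 63--80.

\end{thebibliography}
\end{document}
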